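# Kinetically constrained models out of equilibrium at every density: FA-1f and the supercritical class

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Fredrickson–Andersen one-spin facilitated model (FA-1f) converges exponentially fast to equilibrium from every configuration containing an infection, in every dimension and at every density. In dimension one we prove cutoff at every density. This settles conjectures stated by Martinelli, Shapira and Toninelli. We also prove, at every density, linear mixing for all supercritical kinetically constrained models, and exponential convergence after an arbitrary quench for all models with a closed hemisphere of unstable directions. The proofs combine a local entropy inequality valid for degenerate rates with Hartarsky's Poincaré inequality for general one-dimensional models.

## 1. Introduction

### Models

An *update family* $\mathcal U$ is a finite non-empty collection of finite non-empty subsets of $\mathbb Z^d\setminus\{0\}$. A site $x$ is *infected* in $\eta\in\{0,1\}^{\mathbb Z^d}$ if $\eta_x=1$, and *healthy* otherwise. Let $c_x(\eta)$ be the indicator that $x+U$ is entirely infected for some $U\in\mathcal U$.

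Fix $q\in(0,1)$. The *kinetically constrained model* (KCM) in $\Lambda\subset\mathbb Z^d$ has generator
$$Lf=\sum_{x\in\Lambda}c_x\,(\pi_xf-f).$$
Here $\pi$ is the product Bernoulli$(q)$ measure on $\Lambda$, and $\pi_A$ averages over the spins in $A\cap\Lambda$. **Sites outside $\Lambda$ are permanently infected.** Thus each site of $\Lambda$ has a rate-one clock, and at each ring it is reset by a $q$-coin provided $c_x=1$. The semigroup $P_t$ is reversible for $\pi$. FA-1f is the model in which $c_x=1$ exactly when $x$ has an infected nearest neighbour.

A vector $v$ is *unstable* if some $U\in\mathcal U$ lies in $\{x:x\cdot v<0\}$. Call $u\ne0$ *admissible* if every $v$ with $v\cdot u>0$ is unstable. The family is *supercritical* if an admissible vector exists. We call it *spreading* if, for some $u\neq0$, every $v\ne0$ with $v\cdot u\ge0$ is unstable.

FA-1f and the East model are spreading in every dimension. In dimension one, every family is either spreading or non-ergodic for the trivial reason that long healthy intervals are frozen.

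### Previous results

KCM are not attractive and have no uniform logarithmic Sobolev inequality. Convergence from states far from equilibrium has been proved essentially in two situations.

*Large $q$.* Blondel, Cancrini, Martinelli, Roberto and Toninelli [1] proved convergence for FA-1f when $q>1/2$, at an exponential rate for $d=1$ and a stretched exponential rate for $d\geq2$. Mountford and Valle [19] obtained an exponential rate for $q$ near 1. Hartarsky and F. Toninelli [13] proved exponential convergence and linear mixing for general families with $q$ near 1. For one-dimensional FA-1f with large $q$, the front has a speed [2] and there is cutoff [8].

*Oriented constraints.* Convergence for the East model is known for all $q$ [4, 17]. Chleboun [5] proved linear mixing for oriented families throughout the open ergodic regime, and Lin and Smith [16] proved cutoff for the North-East model.

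Martinelli, Shapira and Toninelli [18, Conjectures 1 and 2] conjecture that, for every $q$, FA-1f on $\mathbb Z$ converges to $\pi$ from any initial law that almost surely has an infection. They conjecture an exponential rate when the distance to the nearest infection has an exponential tail. They also conjecture cutoff for $d=1$ and linear mixing for all $d$. The first conjecture is still listed as open in [10], from November 2026.

### Results

Let $|x|$ be the sup norm and $B_r=\{x\in\mathbb Z^d:|x|\le r\}$. Write $\|\cdot\|$ for total variation distance, and $\|\cdot\|_A$ for the distance between marginals on $A$. All results hold for **every** $q\in(0,1)$.

**Theorem 1.** For FA-1f in any dimension there are $c,C>0$ such that, for every $\Lambda\subset\mathbb Z^d$, every $\eta$ and $x$ with $\eta_x=1$, and every $t\geq 0$,
$$\|\delta_\eta P_t-\pi\|_{x+B_{ct}}\le Ce^{-ct}.$$

Hence, for any initial law $\nu$ on $\mathbb Z^d$,
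$$\|\nu P_t-\pi\|_{B_{ct/2}}\le Ce^{-ct}+\nu(B_{ct/2}\text{ contains no infection}).$$
This proves Conjectures 1 and 2 of [18], in all dimensions. It also shows that every stationary law of FA-1f on $\mathbb Z^d$ is a mixture of $\pi$ and the all-healthy state.

**Theorem 2.** Let $\mathcal U$ be spreading, let $\Lambda=\mathbb Z^d$, and let $\nu$ stochastically dominate a product Bernoulli$(q_0)$ measure with $q_0>0$. Then $\|\nu P_t-\pi\|_{B_t}\le Ce^{-ct}$.

**Theorem 3.** Let $\mathcal U$ be supercritical. There are $\gamma,C>0$ such that for every finite $\Lambda$,
$$\max_\eta\|\delta_\eta P_t-\pi\|\le C\exp(C\operatorname{diam}\Lambda-\gamma t).$$
The mixing time on $\{1,\dots,n\}^d$ is of order $n$.

**Theorem 4.** For FA-1f with $d=1$ there is $v=v(q)>0$ with the following properties. On $\mathbb Z$, if there is initially a rightmost infection, the position $X_t$ of the rightmost infection satisfies $X_t/t\to v$ almost surely. On $\{1,\dots,n\}$, $t_{\rm mix}(\varepsilon)/n\to1/(2v)$ for every $\varepsilon\in(0,1)$.

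**Theorem 5.** For any update family in dimension $d\le2$, every stationary law of the KCM on $\mathbb Z^d$ is reversible.

The case $d=1$ of Theorem 5 is in [18, Section 2], which explains why the argument there fails for $d=2$.

We do not prove convergence or linear mixing for critical families such as FA-2f. We also do not prove Theorem 2 for supercritical families that are not spreading.

### Method

Lemma 2.1 bounds the flow of entropy into a region, with no lower bound on the rates. It implies that a loss of equilibrium spreads at most diffusively. Hartarsky's theorem [12], applied in thin tubes, shows that equilibrium spreads ballistically. At large scales the second effect dominates, whatever the value of $q$, and this permits a comparison with highly supercritical oriented percolation.

Estimating local entropy through boundary terms goes back to Holley and Stroock [14]. Weighted sums of local entropies were used by Fritz [9]. Our final step uses Gross's hypercontractivity argument [11] followed by the spectral gap. This strategy is also due to Holley and Stroock, and was applied to FA-1f in [1].

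### Conventions

Constants $c,C>0$ may change from line to line. They may depend on $d,\mathcal U,q,q_0$, but never on $\Lambda$ or the initial configuration. Let $R$ be the largest norm of an element of a rule.

We use the standard *finite speed of propagation*, obtained by counting chains of clock rings.

**(FS)** There is $v_0\geq1$ such that the following holds for finite $A$ and $\ell\ge v_0t$. There is an event of probability at least $1-C|A|e^{-c\ell}$, depending only on the clocks in $A+B_\ell$ during $[0,t]$, on which the trajectory in $A$ up to time $t$ is determined by the data in $A+B_\ell$. The data are the set $\Lambda$, the initial spins, the clocks and the coins.

In Sections 2–6, $\Lambda$ is finite unless stated otherwise.

## 2. A local entropy inequality

In this section $\mathcal U$ is arbitrary. For a law $\nu=f\pi$, a set $A\subset\mathbb Z^d$ and $x\in\Lambda$, put
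$$H_A=\pi\Big(f\log\frac f{\pi_Af}\Big),\qquad V_x=\pi\big(\operatorname{Var}_x\sqrt f\big),\qquad D_x=\pi\big(c_x\operatorname{Var}_x\sqrt f\big).$$
Note that $D_x\le V_x\le1$.

Let $Q_A$ be the kernel that resamples $A\cap\Lambda$ from $\pi$. Then $H_A$ is the relative entropy of $\nu$ with respect to $\nu Q_A$, and it increases with $A$. The logarithmic Sobolev inequality for product measures [6] gives $\kappa=\kappa(q)$ such that
$$H_A\le\kappa\sum_{x\in A\cap\Lambda}V_x.\tag{2.1}$$

Set $\Delta_A(\nu)=\|\nu-\nu Q_A\|$. We call $\nu$ *fresh on $A$* if $\Delta_A(\nu)=0$. Pinsker's inequality and the identity $Q_{A\cup A'}=Q_AQ_{A'}$ give
$$\Delta_A\le\sqrt{H_A},\qquad \Delta_A\le\sum_{x\in A}\Delta_{\{x\}}.\tag{2.2}$$

We now evaluate these quantities along $\nu P_t$. Differential inequalities are meant in integrated form. By continuity, it suffices to prove the next lemma for strictly positive $f$.

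**Lemma 2.1.** Let $\partial A$ be the set of sites of $\Lambda\setminus A$ within distance $R$ of $A$. Then
$$\frac d{dt}H_A\le-4\sum_{x\in A\cap\Lambda}D_x+4\sum_{x\in\partial A}\sqrt{D_xV_x}.$$

*Proof.* Let $g=\pi_Af$ and $\sigma=q(1-q)$. For a given $x$, write $f^i$ for $f$ with $\eta_x$ set to $i$, and $\nabla_xf=f^1-f^0$. Since $\partial_tf=Lf$,
$$\frac d{dt}H_A=\pi\big(Lf\,\log(f/g)\big)=-\sigma\sum_{x\in\Lambda}\pi\big(c_x\nabla_xf\,\nabla_x\log(f/g)\big).$$

If $x\in A$, then $\nabla_xg=0$. The inequality $(s-s')\log(s/s')\ge4(\sqrt s-\sqrt{s'})^2$ bounds the term of $x$ by $-4D_x$.

If $x\notin A$, define
$$a_i=\sqrt{\pi_A(c_xf^i)},\qquad b_i=\sqrt{\pi_A(f^i)},\qquad i=0,1,$$
so that $a_i\le b_i$. The function $(s,s')\mapsto(s-s')\log(s/s')$ is convex and homogeneous of degree one. By Jensen's inequality for $\pi_A$, the term of $x$ is at most $\sigma\pi(F)$, where
$$F=2(a_1^2-a_0^2)\log\frac{a_0b_1}{a_1b_0}.$$
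The numbers $a_0,a_1$ vanish together, and in that case we set $F=0$.

If $x\notin\partial A$, then $a_i=c_xb_i$ and $F=0$. In general we claim that
$$F\le4|a_1-a_0|\,|b_1-b_0|.$$
By symmetry assume $a_1\ge a_0>0$. We may also assume that the logarithm is positive. Then $\log s\le s-1$ gives
$$F\le4(a_1-a_0)\Big(\frac{a_0b_1}{b_0}-a_1\Big)\le4(a_1-a_0)\frac{a_0}{b_0}(b_1-b_0),$$
and the claim follows from $a_0\le b_0$.

The triangle inequality in $L^2(\pi_A)$ gives $\sigma\pi((a_1-a_0)^2)\le D_x$ and $\sigma\pi((b_1-b_0)^2)\le V_x$. Cauchy–Schwarz completes the proof. ∎

For a weight $w:\mathbb Z^d\to(0,\infty)$, define
$$H_w=\int_0^\infty H_{\{w>s\}}\,ds,\qquad D_w=\sum_{x\in\Lambda}w_xD_x,\qquad V_w=\sum_{x\in\Lambda}w_xV_x,\qquad w_x^+=\max_{x+B_R}w.$$
By monotonicity and (2.1),
$$(\min_Aw)\,H_A\le H_w\le\kappa V_w\le\kappa\sum_{x\in\Lambda}w_x.\tag{2.3}$$
A site $x\in\Lambda$ belongs to $\partial\{w>s\}$ exactly when $w_x\le s<w_x^+$. Integrating Lemma 2.1 over $s$ and using $4ab\le2a^2+2b^2$, we get
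$$\frac d{dt}H_w\le-2D_w+2\sum_{x\in\Lambda}\frac{(w_x^+-w_x)^2}{w_x}V_x.\tag{2.4}$$

**Corollary 2.2.** Suppose $w^+\le(1+\theta)w$. Suppose that $V_w\le MD_w+e(t)$ on some time interval, where $e\geq0$ and $2\theta^2M\le1$. Then on that interval
$$\frac d{dt}H_w\le2\theta^2e(t)\tag{2.5}$$
and
$$\frac d{dt}H_w\le-\frac{H_w}{\kappa M}+\frac{2e(t)}M.\tag{2.6}$$

*Proof.* By (2.4), the derivative is at most $-2D_w+2\theta^2V_w\le-D_w+2\theta^2e$. This gives (2.5). For (2.6), use $D_w\ge(H_w/\kappa-e)/M$. ∎

**Proof of Theorem 5.** Let $\mu$ be stationary on $\mathbb Z^d$ and fix a box $B\supset B_R$. For $\varepsilon\in(0,1)$ and $N\geq1$, take $w_x=(1+|x|)^{-\varepsilon}e^{-|x|/N}$. Since $d\le2$,
$$\sum_x\frac{(w_x^+-w_x)^2}{w_x}\le C\sum_x\Big(\frac{\varepsilon^2}{(1+|x|)^2}+\frac1{N^2}\Big)w_x\le C(\varepsilon+N^{-\varepsilon}).$$
Start the process in a finite $\Lambda\supset B$ from the marginal of $\mu$. By (2.3) and (2.4),
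$$\frac1t\int_0^tD_0(s)\,ds\le\frac\kappa{t}\sum_xw_x+C(\varepsilon+N^{-\varepsilon}).$$
By the triangle inequality in $L^2(\pi_{\Lambda\setminus B})$, replacing a law by its marginal on $B$ can only decrease $D_0$. As $\Lambda\uparrow\mathbb Z^d$, this marginal tends at each time to the marginal $\mu_B$ of $\mu$.

Now let $t\to\infty$, $N\to\infty$ and $\varepsilon\to0$, in this order. We obtain $D_0=0$ for $\mu_B$. As $B$ is arbitrary, this is detailed balance at the origin. The same argument applies at every site. ∎

## 3. Tubes and linear mixing

We use the following case of [12, Theorem 1].

**Theorem H (Hartarsky).** Consider a KCM with parameter $q$ on a finite interval of $\mathbb Z$, with arbitrary site-dependent update families of range at most $R'$. Unconstrained and frozen sites are allowed. There is $K=K(q,R')$ such that, for every irreducible component $\mathcal C$ and every function $g$,
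$$\operatorname{Var}_{\pi(\cdot|\mathcal C)}(g)\le K\sum_x\pi(c_x\operatorname{Var}_xg\mid\mathcal C).$$

From now on $\mathcal U$ is supercritical and $u$ is admissible. Let $Z$ be the Minkowski sum of the segments $[-x,x]$, where $x$ ranges over the coordinate vectors and all elements of rules. It is a symmetric convex polytope. We replace $u$ by a positive integer multiple, so that the sets $Z+ju$, $j\in\mathbb Z$, are disjoint.

The next lemma is a version of the quasi-stable droplet construction of [3].

**Lemma 3.1.** Let $a\in\mathbb R^d$ and $\ell\geq0$. If all lattice points of $a+Z$ are infected, then all lattice points of $a+Z+[0,\ell]u$ can be infected one after another, using only rules contained in that set.

*Proof.* For a lattice point $z$ of the set, let $s(z)$ be the least $s\ge0$ with $z\in a+Z+su$. Let $\mathcal N(z)$ be the cone of outer normals of $Z'=a+Z+s(z)u$ at $z$. We use lexicographic induction on $(s(z),\dim\mathcal N(z))$. Points with $s(z)=0$ are already infected.

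If $s(z)>0$, minimality gives $v\in\mathcal N(z)$ with $v\cdot u>0$. Choose $U\in\mathcal U$ contained in $\{x:x\cdot v<0\}$, and let $x\in U$.

Since $z$ maximises the scalar product with $v$ over $Z'$, the segment $[-x,x]$ contributes its endpoint $-x$ in any representation of $z$. Hence $z+x$ and $z+2x$ lie in $Z'$, and $s(z+x)\le s(z)$.

Suppose equality holds. As $z+x$ is the midpoint of $z$ and $z+2x$, we have $\mathcal N(z+x)\subset\mathcal N(z)\cap x^\perp$. This cone has smaller dimension than $\mathcal N(z)$, because $v\notin x^\perp$. So every point of $z+U$ precedes $z$ in the induction. ∎

For $y\in\mathbb Z^d$ and an integer $\ell\geq1$, define the tube and the event
$$\Gamma_y^\ell=(y+Z-[0,\ell]u)\cap\mathbb Z^d,$$
$$G_y^\ell=\{\text{for some }j\in\{1,\dots,\ell\},\ (y+Z-ju)\cap\mathbb Z^d\text{ is entirely infected}\}.$$
The event depends only on the spins in $\Gamma_y^\ell\setminus\{y\}$, and $\pi((G_y^\ell)^c)\le e^{-c\ell}$. If $u\in\mathbb Z^d$, then
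$$G^\ell_{y-ju}\subset G_y^{\ell+j}\qquad\text{for all integers }j\ge0.\tag{3.1}$$

**Lemma 3.2.** For every law $\nu$, every $y\in\Lambda$ and every $\ell$,
$$V_y\le C\sum_{x\in\Gamma_y^\ell\cap\Lambda}D_x+\nu\big((G_y^\ell)^c\big).$$

*Proof.* Write $g=\sqrt f$, $G=G_y^\ell$ and $\Gamma=\Gamma_y^\ell\cap\Lambda$. Since $G$ does not depend on $\eta_y$, we have $\pi(1_{G^c}\operatorname{Var}_yg)\le\nu(G^c)$.

Freeze the spins outside $\Gamma$, and list the sites of $\Gamma$ by increasing $x\cdot u$. Sites within distance $R$ of each other are a bounded number of places apart in the list. So the dynamics in $\Gamma$ is a one-dimensional KCM as in Theorem H, with $R'$ bounded.

By Lemma 3.1, a configuration in $G$ and its flip at $y$ can be brought to a common configuration by legal moves in $\Gamma$. Thus $G\cap\mathcal C$ is invariant under the flip at $y$, for every component $\mathcal C$. It follows that
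$$\pi_\Gamma(1_{G\cap\mathcal C}\operatorname{Var}_yg)\le\pi_\Gamma\big(1_{\mathcal C}\,(g-\pi_\Gamma(g|\mathcal C))^2\big)\le K\sum_{x\in\Gamma}\pi_\Gamma(1_{\mathcal C}\,c_x\operatorname{Var}_xg).$$
Sum over $\mathcal C$ and average over the frozen spins. ∎

**Proof of Theorem 3.** Take $w_x=e^{-\theta x\cdot u}$ with $\theta\le1$, so that $w^+\le(1+C\theta)w$. The exterior is infected, so for $\ell$ large enough $G_y^\ell$ holds surely for every $y\in\Lambda$.

If $x\in\Gamma_y^\ell$, then $y\in x+Z+[0,\infty)u$. These sites $y$ have total weight at most $Cw_x/\theta$. Lemma 3.2 therefore gives
$$V_w\le(C/\theta)D_w.$$
Corollary 2.2 applies with $e=0$ once $\theta$ is a small enough constant. It yields $H_w(t)\le e^{-ct}H_w(0)$. By (2.3),
$$H_\Lambda(t)\le\kappa|\Lambda|\exp(C\operatorname{diam}\Lambda-ct),$$
and (2.2) gives the stated bound.

For the lower bound on $\{1,\dots,n\}^d$, start from the healthy configuration. By (FS), the central box of side $n/2$ is still healthy at time $cn$ with probability tending to one. ∎

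In particular, the spectral gap in every finite $\Lambda$ is at least $\gamma$.

## 4. A region in equilibrium grows

We now replace the infected boundary by a region that is initially fresh. In this section $u\in\mathbb Z^d$ is admissible, $T$ is a large integer, and
$$r=\lceil T^{0.9}\rceil,\qquad m=\lceil T^{0.2}\rceil,\qquad\theta=T^{-0.7},\qquad\lambda=T^{-0.9}.$$
Define
$$\psi_x(\eta)=\int_0^T\sum_{y\in\mathbb Z^d}e^{-\theta|y-x|}\,\mathbb P_\eta\big(\eta(t)\notin G_y^m\big)\,dt.$$

**Lemma 4.1.** There is $b>0$ such that the following hold for all large $T$.

(a) If $\nu$ is fresh on $x+B_r$, then $\nu(\psi_x)\le e^{-cT^{0.2}}$.

(b) If $\nu(\psi_x)\le e^{-T^{0.15}}$, then $\Delta_{\{x+ju\}}(\nu P_T)\le e^{-cT^{0.1}}$ for all integers $0\le j\le bT$.

*Proof.* Take $x=0$. Set
$$w_y=e^{-\theta|y|},\qquad\rho_y(t)=\nu P_t((G_y^m)^c),\qquad\Phi(t)=\sum_{y\in\mathbb Z^d}w_y\rho_y(t),$$
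so that $\nu(\psi_0)=\int_0^T\Phi$.

(a) Since $\theta m\le1$, the weight varies by a bounded factor on each tube $\Gamma_y^m$. Lemma 3.2 gives $V_w\le CmD_w+\Phi$. Since $\theta^2m\to0$, (2.5) gives
$$\frac d{dt}H_w\le C\theta^2\Phi.\tag{4.1}$$

We next bound $\Phi$ by the entropy. Each tube $\Gamma_y^m$ meets at most $Cm$ others. So $\mathbb Z^d$ splits into at most $Cm$ classes, in each of which the tubes are disjoint.

Fix a finite set $A$ and one class. Let $N$ count the sites $y$ of that class for which $\Gamma_y^m\subset A$ and $G_y^m$ fails. Under $\nu P_tQ_A$, this is a sum of independent indicators, each of mean at most $e^{-cm}$. The entropy inequality gives $\nu P_t(N)\le H_A+\log\pi(e^N)$. Summing over the classes,
$$\sum_{y:\,\Gamma_y^m\subset A}\rho_y\le CmH_A+2e^{-cm}|A|.$$
Take $A=\{w>s\}$ and integrate over $s$ to get
$$\Phi\le CmH_w+C\theta^{-d}e^{-cm}.\tag{4.2}$$

At time zero, freshness gives $H_{\{w>s\}}=0$ for $s\ge e^{-\theta r}$. Hence
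$$H_w(0)\le\kappa\sum_y\min(w_y,e^{-\theta r})\le C\theta^{-d}e^{-\theta r/2}.$$
We have $\theta r\ge T^{0.2}$ and $\theta^2mT\to0$. So (4.1), (4.2) and Gronwall's lemma bound $H_w$, and then $\Phi$, by $e^{-cT^{0.2}}$ on $[0,T]$.

(b) For $y\in\mathbb Z^d$ put
$$j(y)=\Big\lfloor\frac{\max(y\cdot u,0)}{u\cdot u}\Big\rfloor,\qquad\bar y=y-j(y)u,\qquad W_y=e^{-\lambda j(y)}w_{\bar y}.$$
The function $\log W$ is $C\theta$-Lipschitz on $\mathbb Z^d$, and $\sum_yW_y\le T^C$. By Lemma 3.2 and (3.1),
$$V_y\le C\sum_{z\in\Gamma_y^{j(y)+m}\cap\Lambda}D_z+\rho_{\bar y}.\tag{4.3}$$

Suppose $z\in y+Z-su$ with $0\le s\le j(y)+m$, and let $i=\min(\lfloor s\rfloor,j(y))$. Then
$$W_y=e^{-\lambda i}W_{y-iu},\qquad |y-iu-z|\le Cm,\qquad i\ge s-m-1.$$
Thus $W_y\le Ce^{-\lambda s}W_z$. The sites $y$ whose tube in (4.3) contains a given $z$ therefore have total weight at most $CW_z/\lambda$. Also, $y\mapsto(\bar y,j(y))$ is injective. Multiplying (4.3) by $W_y$ and summing gives
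$$V_W\le(C/\lambda)(D_W+\Phi).$$

Since $\theta^2/\lambda\to0$, (2.6) applies and yields
$$H_W(T)\le T^Ce^{-c\lambda T}+C\nu(\psi_0)\le e^{-cT^{0.1}}.$$
Finally, $W_{ju}=e^{-\lambda j}\ge e^{-bT^{0.1}}$ for $0\le j\le bT$. Take $b$ small and apply (2.3) and (2.2). ∎

### Good sites

Assume from now on that $\mathcal U$ is spreading. The unit vectors that are not unstable form a compact subset of an open hemisphere. So the admissible vectors contain an open cone, and we can choose admissible $u_1,\dots,u_J\in\mathbb Z^d$ spanning $\mathbb R^d$. For FA-1f we choose a common multiple of the $2d$ vectors $\pm e_i$.

For a small constant $b'\le1$ and $k=\lfloor b'T\rfloor$, the set $\sum_l[0,\lfloor bT\rfloor]u_l$ contains $a+B_{3k}$ for some $a\in\mathbb Z^d$. For FA-1f we take $a=0$. Put $\tau=JT$ and $C_0=v_0+2$. Unless stated otherwise, $G$ and $\psi$ refer to $u=u_1$.

Call a site $x\in\mathbb Z^d$ *good* in $\eta$ if both of the following hold:

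1. $\eta\in G_y^m$ for all $y\in x+B_k$.
2. $\psi_y(\eta')\le e^{-T^{0.15}}$ for all $y\in x+B_{Jr}$ and all $\eta'$ that agree with $\eta$ on $x+B_{C_0T}$.

For a given $\Lambda$, this event depends only on the spins in $x+B_{C_0T}$.

**Lemma 4.2.** As $T\to\infty$, the following hold uniformly in $\Lambda$, $x$ and the initial state.

(a) Under any law fresh on $x+B_{2k}$, the site $x$ is good with probability $1-o(1)$.

(b) If $x$ is good at time $0$ and $e\in B_1$, then $x+a+ke$ is good at time $\tau$ with probability $1-o(1)$.

*Proof.* (a) Condition 1 fails with probability at most $|B_k|e^{-cm}$. By Lemma 4.1(a) and Markov's inequality, with probability $1-o(1)$ we have $\psi_y(\eta)\le\frac12e^{-T^{0.15}}$ for all $y\in x+B_{Jr}$.

The terms of $\psi_y$ indexed by sites at distance more than $T$ from $y$ total at most $e^{-cT^{0.3}}$. The other terms involve only the trajectory in $x+B_{2T}$. So (FS) gives $|\psi_y(\eta)-\psi_y(\eta')|\le e^{-cT^{0.3}}$ for $\eta'$ as in condition 2. This proves (a).

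(b) For $1\le i\le J$, let
$$A_i=x+B_{(J+1-i)r}+\sum_{l\le i}\{0,\dots,\lfloor bT\rfloor\}u_l.$$
These sets have size polynomial in $T$. By condition 2, Lemma 4.1(b) and (2.2), the law at time $T$ is within $o(1)$ of a law fresh on $A_1$.

Suppose $\nu$ is fresh on $A_i$ with $i<J$. Apply both parts of Lemma 4.1, in direction $u_{i+1}$, at every $y$ with $y+B_r\subset A_i$. This gives $\Delta_{A_{i+1}}(\nu P_T)=o(1)$.

Since $P_T$ contracts total variation, the law at time $\tau$ is within $o(1)$ of a law fresh on $A_J$. For large $T$, the set $A_J$ contains $x+a+B_{3k}$. Now apply (a). ∎

## 5. Few long tubes are empty

### Comparison with oriented percolation

Consider the graph with vertices $(z,j)\in\mathbb Z^d\times\{0,1,\dots\}$ such that $z_1+j$ is even, and bonds $(z,j)\to(z',j+1)$ for $|z-z'|\le1$. We call $j$ the *level*.

A *sheet* is the subgraph obtained by prescribing the last $d-1$ coordinates at each level, by a sequence with steps of norm at most one. It is *flat* if that sequence is constant. Every sheet is a copy of the planar oriented lattice.

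Fix a bond parameter $p_0<1$ close to one. We use the following standard facts about planar oriented percolation [7], and their time reversals.

- **(P1)** The cluster of a set $A$ of vertices in one level is finite with probability at most $e^{-c|A|}$.
- **(P2)** The cluster of a vertex is finite and of height at least $n$ with probability at most $Ce^{-cn}$.
- **(P3)** There is $\beta\in(0,1/10)$ with the following property. Take two vertices $n$ levels apart, at horizontal distance at most $2\beta n$. The probability that each is joined to the level of the other, but they are not joined to each other, is at most $Ce^{-cn}$.

Fact (P3) is the usual consequence of the crossing of planar paths and the large deviation bound for the edges of a cluster.

Given a starting time $s_0$, call $(z,j)$ *good* if the site $kz+ja$ is good at time $s_0+j\tau$. The *cube* of this vertex is $kz+ja+B_k$. The cubes of each level cover $\mathbb Z^d$.

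Condition on the past up to level $j$. For each vertex of level $j+1$ with a good parent, consider the event that it is good and that the event in (FS) holds for the box determining its goodness, with $\ell=v_0\tau$. By Lemma 4.2(b), these events have probability $1-o(1)$. Their range of dependence in the graph is bounded uniformly in $T$, since $\tau/k$ is bounded.

By the Liggett–Schonmann–Stacey theorem [15], a field with bounded dependence range and marginals close enough to one dominates a product field of any prescribed density less than one. We **fix $T$** large enough and apply this level by level, with independent auxiliary randomness. We obtain an independent bond percolation of parameter $p_0$ with two properties:

- the bonds above level $j$ are independent of the past up to level $j$;
- an open bond starting at a good vertex ends at a good vertex.

Constants may now depend on $T$.

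Good sites can also be created directly.

**(N)** Suppose $x+B_{C_0T+R}$ is entirely infected, and fix a duration in $[\tau/2,2\tau]$. There is an event of probability at least $c$, depending only on the clocks and coins in that box, on which $x$ is good after that duration.

Indeed, a good configuration exists by Lemma 4.2(a). Update each site $y$ of $(x+B_{C_0T})\cap\Lambda$ once, to its value in that configuration, in order of decreasing $y\cdot u$. Allow no other ring in the larger box. Each update is legal because $u$ is unstable.

### The estimate

Put $\delta=\beta k/(10\tau)$. For a set $Y\subset\mathbb Z^d$ and a time $t$, we consider two alternative hypotheses on the initial law $\nu$.

- **(I)** The model is FA-1f, and almost surely every site of $Y$ is within distance $\delta t$ of an infection.
- **(II)** $\nu$ dominates the product Bernoulli$(q_0)$ measure on $\Lambda$.

Let $\ell=\lceil\sqrt t\rceil$ and $N_Y(\eta)=\#\{y\in Y:\eta\notin G_y^\ell\}$.

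**Proposition 5.1.** Let $\varepsilon>0$ and $|Y|\le t^{d+1}$. Under (I) or (II), with constants that may depend on $\varepsilon$,
$$\mathbb P_\nu\big(N_Y(\eta(s))>\varepsilon t\big)\le Ce^{-ct}\qquad\text{for all }s\in[t,2t].$$

*Proof.* We may take $t$ large. Write $s=s_0+n\tau$ with $s_0\in[\tau,2\tau)$, and use the comparison above. For $y\in Y$ let
$$I_y=\{y-iu:0\le i\le\ell-m\}.$$
Call a vertex of level $n$ *relevant* if its cube meets some $I_y$. There are at most $t^C$ relevant vertices. A *root* is a good vertex whose cluster in its flat sheet is infinite.

*Step 1. For each relevant $(z,n)$, with probability at least $1-Ce^{-ct}$ there is a root $(x,j)$ with $j\le\beta n$ and $|x-z|\le\beta n$.*

Under (II), choose at least $cn$ vertices $(x,0)$ with $|x-z|\le\beta n$ whose boxes in (N) are disjoint. By (N), their goodness indicators dominate independent Bernoulli variables with a fixed positive mean. So at least $cn$ of them are good, except with probability $Ce^{-cn}$. Conclude by (P1) and the independence of distinct flat sheets.

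Under (I), follow an infection that starts within distance $2\delta t$ of $kz$. When it heals it has an infected neighbour, and we follow that neighbour instead. The followed infection jumps at rate at most one.

We perform successive trials, the first beginning at level 0. A trial beginning at level $j$ picks a vertex of level $j+1$ whose cube contains the current position of the followed infection. If that vertex is not good, the trial ends at level $j+1$. Otherwise it ends at the first level that the cluster of the vertex in its flat sheet fails to reach. The next trial then begins.

With probability at least $c$, the followed infection fills the box in (N) in time $\tau/2$. So, given the past, the chosen vertex is good with probability at least $c$. The duration $\zeta$ of the trial is therefore infinite with conditional probability at least $c$. By (P2), there is $c'>0$ such that
$$\mathbb E\big[e^{c'\zeta}1_{\{\zeta<\infty\}}\mid\text{past}\big]\le1-c'.$$
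Summing a geometric series shows that some trial never ends, and that the level $j$ of its root $(x,j)$ has an exponential tail.

Except with probability $Ce^{-ct}$, we thus have $j\le\delta n$, and the followed infection has made at most $4\delta t$ jumps by that level. Then $k|x-z|\le7\delta t\le\beta nk$, as required.

*Step 2.* Let $\mathcal B$ be the set of vertices of level $n$ that are joined to level 0 within their flat sheet. By (P1), for every deterministic set $A$ of vertices of level $n$,
$$\mathbb P(A\cap\mathcal B=\varnothing)\le e^{-c|A|}.\tag{5.1}$$
*We claim that, with probability at least $1-Ce^{-ct}$, every relevant vertex of $\mathcal B$ is good.*

Fix $(z,n)$ and $(x,j)$ with $j\le\beta n$ and $|x-z|\le\beta n$. Choose a deterministic sheet that agrees with the flat sheet of $(x,j)$ up to level $n/3$, and with that of $(z,n)$ from level $2n/3$ on.

Suppose $(x,j)$ has an infinite cluster in its flat sheet and $(z,n)\in\mathcal B$. In the chosen sheet, the forward cluster of $(x,j)$ and the backward cluster of $(z,n)$ then both have height at least $n/5$. By (P2) and (P3), the probability that this happens without the two vertices being joined is at most $Ce^{-cn}$.

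A union bound over the polynomially many pairs, together with Step 1, proves the claim.

*Step 3.* If $G_y^\ell$ fails at time $s$, then no vertex of level $n$ whose cube meets $I_y$ is good. This follows from (3.1) and condition 1 in the definition of a good site.

Each $I_y$ meets at most $2\ell$ others. So if $N_Y(\eta(s))>\varepsilon t$, there are $h=\lceil\varepsilon t/(3\ell)\rceil$ sites $y\in Y$ at which $G_y^\ell$ fails and whose sets $I_y$ are disjoint. The union of these sets meets at least $c\varepsilon t$ cubes. On the event of Step 2, none of the corresponding vertices belongs to $\mathcal B$.

There are at most $|Y|^h=e^{O(\sqrt t\log t)}$ choices of the $h$ sites. A union bound using (5.1) completes the proof. ∎

## 6. Exponential convergence

**Proposition 6.1.** Suppose $|\Lambda|\le t^{d+1}$ and that (I) or (II) holds with $Y=\Lambda$. Then $\|\nu P_{3t}-\pi\|\le Ce^{-ct}$.

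*Proof.* Take $t$ large, $\varepsilon=\gamma/\kappa$ and $S=\{N_\Lambda\le\varepsilon t\}$. After any stopping time, no clock rings for a time $1/|\Lambda|$ with probability $e^{-1}$. Hence Proposition 5.1 gives
$$\mathbb P_\nu\big(\eta(s)\notin S\text{ for some }s\in[t,3t/2]\big)\le e|\Lambda|\int_t^{2t}\mathbb P_\nu(\eta(s)\notin S)\,ds\le Ce^{-ct}.\tag{6.1}$$

Let $\mathcal E(g,g')=-\pi(gLg')$. By (2.1), Lemma 3.2 and homogeneity, every $g\ge0$ supported on $S$ satisfies
$$\operatorname{Ent}_\pi(g^2)\le M\mathcal E(g,g)+\gamma t\,\pi(g^2),\qquad M=C\sqrt t.\tag{6.2}$$

Let $h_s$ be the density with respect to $\pi$ of the sub-probability measure
$$\mathbb P_\nu\big(\eta(t+s)\in\cdot\,,\ \eta(s')\in S\text{ for all }s'\in[t,t+s]\big).$$
It is supported on $S$ and solves $\partial_sh_s=1_SLh_s$.

Put $p=p(s)=1+|\Lambda|^{-1}e^{4s/M}$, so that $p'=4(p-1)/M$. Use (6.2) and the standard inequality [6]
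$$\mathcal E(h^{p-1},h)\ge\frac{4(p-1)}{p^2}\mathcal E(h^{p/2},h^{p/2}).$$
With norms taken in $L^p(\pi)$, they give
$$\frac d{ds}\log\|h_s\|_p=\frac{p'}{p^2}\frac{\operatorname{Ent}_\pi(h_s^p)}{\pi(h_s^p)}-\frac{\mathcal E(h_s^{p-1},h_s)}{\pi(h_s^p)}\le\gamma t\,\frac{p'}{p^2}.$$

Since $\pi(h_0)\le1$ and $h_0\le\min(q,1-q)^{-|\Lambda|}$, we have $\|h_0\|_{p(0)}\le C$. The exponent $p$ reaches 2 at time $s_*=(M/4)\log|\Lambda|\le t/2$. Therefore
$$\|h_{s_*}\|_2\le Ce^{\gamma t/2}.$$

By (6.1), $h_{s_*}\pi$ differs from $\nu P_{t+s_*}$ by a positive measure of mass at most $Ce^{-ct}$. Run the process without killing for the remaining time $2t-s_*\ge t$. The spectral gap gives
$$\|P_{2t-s_*}h_{s_*}-\pi(h_{s_*})\|_2\le Ce^{-\gamma t/2},$$
and the proposition follows. ∎

**Proof of Theorem 2.** By (FS), we may replace $\mathbb Z^d$ by $\Lambda=B_{(1+v_0)t}$ at a cost $Ce^{-ct}$. Apply Proposition 6.1 under (II), with $t/3$ in place of $t$. ∎

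**Proof of Theorem 1.** By translation and (FS), assume that $x=0$ and that $\Lambda$ is finite. Take $t$ large and write $t=t_1+3t_2$ with $t_2=\delta t_1/(6v_0)$.

Hypothesis (I) holds for the time $t_1$ and the set $Y=B_{\delta t_1}$. By Proposition 5.1, except with probability $Ce^{-ct}$, at time $t_1$ at most $\delta t_2/2$ sites of $Y$ have no infection within distance $C\sqrt t$. Each $y\in Y$ has more than $\delta t_2/2$ sites of $Y$ within distance $\delta t_2/2$. So on this event every site of $Y$ is within distance $\delta t_2$ of an infection.

Condition on such a configuration at time $t_1$, and continue with the KCM in $\Lambda\cap Y$. By Proposition 6.1, after time $3t_2$ its law is within $Ce^{-ct}$ of equilibrium. By (FS), it agrees with the original process on $B_{\delta t_1/2}$, except with probability $Ce^{-ct}$. ∎

## 7. The front and cutoff in dimension one

We prove Theorem 4. Theorem 1 gives $c_1\in(0,1]$ such that, in any $\Lambda\subset\mathbb Z$, if $\eta_x=1$ and $I\subset x+B_{c_1t}$, then
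$$\mathbb P_\eta(I\text{ is entirely healthy at time }t)\le Ce^{-c|I|}.\tag{7.1}$$
In particular, on $\mathbb Z$ or on $\{1,2,\dots\}$, the rightmost infection, which we call the *front*, satisfies
$$\mathbb P_\eta(X_t-X_0<c_1t/2)\le Ce^{-ct}.\tag{7.2}$$

On $\mathbb Z$, the front jumps by $+1$ at rate $q$ and by $-1$ at rate $(1-q)\phi$, where $\phi(\eta)=\eta_{X-1}$. The process seen from the front is Feller on the compact set of configurations with $X=0$. In Steps 1–3 we show that all its invariant laws give $\phi$ the same mean.

For an integer $K$, let $\mathcal S_K$ be the set of configurations with $X=0$ that are infected on $[-K,0]$ and have an infection within distance $2x^{1/10}$ of $-x$ for every $x\ge K$.

*Step 1. Every invariant law $\mu$ satisfies $\mu(\mathcal S_K)>0$ for all large $K$.*

Let $x$ be large, $\ell=x^{1/10}$ and $t=\lceil2x/c_1\rceil$. Start from $\mu$. By (7.1), (7.2) and Poisson tail bounds, the following all hold except with probability $Cte^{-c\ell}$:

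- $X_t\ge x$;
- the front jumps at most $\ell/2$ times in each interval $[s,s+1]$ with integer $0\le s<t$;
- the front jumps fewer than $x$ times in $[t-x/2,t]$;
- for each integer $0\le s\le t-x/2$, the set $X_s+B_{\ell/2}$ contains an infection at time $t$.

On this event the front visited $X_t-x$ before time $t-x/2$, so $X_t-x+B_\ell$ contains an infection at time $t$. By invariance and a union bound, for large $K$ the following has $\mu$-probability at least $1/2$: for every $x\ge K$ there is an infection within distance $x^{1/10}$ of $-x$.

Run the process for unit time from such a configuration. With positive probability, the sites $-1,\dots,-K$ ring once each, in this order, with coins equal to 1, and there is no other ring in $[-K,1]$. Conditionally on this event, follow each of the above infections as in Section 5. For large $K$, with probability at least $1/2$, the infection associated with $x$ moves at most $x^{1/10}$, for every $x\ge K$. The resulting configuration is in $\mathcal S_K$. Invariance proves the claim.

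*Step 2. Let $\eta\in\mathcal S_K$ with $K$ large, and let $\eta'$ be obtained by infecting a site $-x$ with $x>K$. Then*
$$\sup_{t\ge0}|P_t\phi(\eta)-P_t\phi(\eta')|\le Ce^{-cx^{1/4}}.\tag{7.3}$$

Put $t_0=\sqrt x$ and $\ell=\lceil x^{1/4}\rceil$. For $t\le t_0$, the bound follows from (FS) and the bounded jump rate of the front.

For $t\ge t_0$, work first in a large finite interval. In both initial configurations, every $y\in-x+B_{x/2}$ is within distance $3x^{1/10}$ of an infection. By Theorem 1, at each time in $[t_0/2,t_0]$, the event $G_y^\ell$ fails with probability at most $Ce^{-c\ell}$ for each such $y$.

Take $w_y=e^{-|y+x|/t_0}$. The sites outside $-x+B_{x/2}$ have total weight at most $Ce^{-c\sqrt x}$. So on this time interval Lemma 3.2 gives
$$V_w\le C\ell D_w+Ce^{-c\ell}.$$
By (2.3) and (2.6), $H_w(t_0)\le Ce^{-c\ell}$. Thus both laws at time $t_0$ satisfy $\Delta_A\le Ce^{-c\ell}$ for $A=-x+B_{2v_0t_0}$.

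By (FS), their marginals outside $A$ are within $Ce^{-ct_0}$ of each other. So the full laws are within $Ce^{-c\ell}$ at time $t_0$, and hence at all later times. Letting the interval increase to $\mathbb Z$ proves (7.3).

*Step 3. The speed.*

Let $\eta^*$ be the configuration infected exactly on $(-\infty,0]$. Infect the missing sites one at a time, and use (7.3) and the Feller property. This gives
$$\sup_{\eta\in\mathcal S_K}\ \sup_{t\geq0}|P_t\phi(\eta)-P_t\phi(\eta^*)|\longrightarrow0\qquad(K\to\infty).$$

If $\mu$ is an ergodic invariant law, then $t^{-1}\int_0^tP_s\phi\,ds\to\mu(\phi)$ holds $\mu$-almost everywhere. By Step 1, it holds at some point of $\mathcal S_K$ for every large $K$. Hence it holds at $\eta^*$.

So all ergodic invariant laws, and therefore all invariant laws, give $\phi$ the same mean $\bar\phi$. By compactness and the Feller property, $t^{-1}\int_0^tP_s\phi\,ds\to\bar\phi$ uniformly. Thus, uniformly in $\eta$,
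$$\frac{\mathbb E_\eta(X_t-X_0)}t\longrightarrow v:=q-(1-q)\bar\phi.$$
By (7.2), $v>0$.

We claim that for every $\varepsilon\in(0,1)$, both on $\mathbb Z$ and on $\{1,2,\dots\}$,
$$\sup_\eta\mathbb P_\eta(|X_t-X_0-vt|>\varepsilon t)\le C_\varepsilon e^{-c_\varepsilon t}.\tag{7.4}$$
Fix $t_1$ so large that the mean increment over time $t_1$ is within $\varepsilon t_1/4$ of $vt_1$. On the half-line, (FS) ensures this whenever the front starts at distance at least $Ct_1$ from the boundary. By (7.2), that condition holds at all multiples of $t_1$ in $[\varepsilon t/10,t]$, except with exponentially small probability.

The absolute increments are conditionally dominated by Poisson$(t_1)$ variables. The exponential Markov inequality for the sum of the centred increments, together with a Poisson bound for the initial and final time intervals, gives (7.4).

The almost sure convergence on $\mathbb Z$ follows by the Borel–Cantelli lemma and the bounded jump rate.

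*Step 4. Cutoff.*

Let $\Lambda=\{1,\dots,n\}$ and let $y$ be initially healthy. Until $y$ is first infected, the configurations on its two sides evolve as two half-line processes, one of them reflected. The site $y$ is first infected when one of the two fronts reaches it.

For the upper bound, (7.4) shows that with probability $1-o(1)$, uniformly in the initial state, every site has been infected at some time before $(1+\varepsilon)n/(2v)$. Apply (7.1) and the strong Markov property. With probability $1-o(1)$, at time $(1+2\varepsilon)n/(2v)$ every site is within distance $\sqrt n$ of an infection. By Proposition 6.1 with $t=\varepsilon n$, the law is within $o(1)$ of $\pi$ after a further time $3\varepsilon n$.

For the lower bound, start from the healthy configuration and take $y=\lfloor n/2\rfloor$. Use (7.4) at integer times and the bounded jump rate. With probability $1-o(1)$, both fronts stay at distance more than $\varepsilon n/4$ from $y$ until time $(1-\varepsilon)n/(2v)$. The interval $y+B_{\varepsilon n/4}$ is then entirely healthy, an event of $\pi$-probability $o(1)$.

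Since $\varepsilon$ is arbitrary, Theorem 4 follows. ∎
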